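\documentclass[10pt, a4paper]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\allowdisplaybreaks

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\Dif}{\mathrm{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\Re}{\mathbf{Re}}
\renewcommand{\Im}{\mathbf{Im}}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{nonumthm}{Theorem}
\newtheorem*{maincor}{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Closed Lagrangian Self-Shrinkers \\ of Higher Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
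    Let $S$ be a closed surface of even Euler characteristic,
    orientable or not.  It is shown that, with finitely many
    exceptions, $S$ has a Lagrangian immersion into $\C^{2}$ which
    shrinks homothetically under mean curvature flow and is not a
    multiple cover.  The closed examples known before are tori and
    Klein bottles.  The immersions are obtained from an elliptic
    boundary value problem in which the boundary is held on a fine
    scaffold of Lagrangian planes.  The same problem has two further
    consequences.  The first is that every toric K\"ahler-Einstein
    Fano manifold of dimension $n \geq 2$ contains immersed minimal
    Lagrangian copies of $S_{g} \times T^{n-2}$, for all large genera
    $g$ if $n=2$ and for all $g \geq 2$ if $n \geq 3$.  The second is
    that $\C^{2}$ contains closed immersed Hamiltonian stationary
    Lagrangian surfaces of every large genus.
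\end{abstract}

\section{Introduction and Statement of Results}

A \emph{Lagrangian self-shrinker} is a Lagrangian immersion $X :
\Sigma \rightarrow \C^{n}$ whose dilates $\sqrt{-t} \, X$, for $t<0$,
move by mean curvature.  In other words, $X$ solves the system
\begin{equation}
    \begin{gathered}
	X^{\ast} \omega = 0 \\
	H + \tfrac{1}{2} X^{\perp} = 0 \, ,
    \end{gathered}
    \label{eqn:shrinker}
\end{equation}
where $\omega$ is the standard symplectic form, $H$ is the mean
curvature vector and $\perp$ denotes the normal component.  These
immersions model the Type I singularities of Lagrangian mean curvature
flow.

The closed solutions for $n=1$ were classified by Abresch and Langer
\cite{al}.  For $n=2$, the first question to ask is which closed
surfaces occur.  A Lagrangian immersion into $\C^{2}$ trivializes the
complexified tangent bundle, so the Euler characteristic must be even.
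One further restriction is known \cite{smoczyk}.

\begin{nonumthm}[Smoczyk, 2000]
    No Lagrangian immersion of the sphere into $\C^{2}$ is a
    self-shrinker.
\end{nonumthm}

Tori, on the other hand, are plentiful.  Besides products of
Abresch-Langer curves, there are the tori of Anciaux \cite{anciaux} and
those of Lee and Wang \cite{lw}, some of which cover Klein bottles
\cite{cl}.  Chen \cite{chen} has just found infinitely many more for
each pair of distinct coprime positive weights of a circle action.
Chen and Ma \cite{cm} have developed a compactness theory that allows
any genus, but no closed example of negative Euler characteristic seems
to have been found.  The purpose of this paper is to show that such
examples exist, and that parity is the only obstruction apart from
finitely many cases.  Throughout, $S_{g}$ is the closed orientable
surface of genus $g$, and an immersion is called \emph{simple} if some
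point has exactly one preimage.  A simple immersion is not a multiple
cover of another one.

\begin{mainthm}[Higher Genus Theorem]
    There are constants $g_{0}$ and $C$ such that, for every integer
    $g \geq g_{0}$, both $S_{g}$ and the closed non-orientable surface
    of Euler characteristic $-2g$ admit smooth, simple, Lagrangian
    self-shrinking immersions into $\C^{2}$.  Their areas lie between
    $C^{-1} \sqrt{g}$ and $C \sqrt{g}$.
\end{mainthm}

\noindent \textsc{Remark:} The constant $g_{0}$ is not explicit, and
the finitely many remaining surfaces, among them $S_{2}$, are not
treated here.  The examples are unbranched but not embedded.  In the
orientable case this cannot be helped, since a closed orientable
embedded Lagrangian surface in $\C^{2}$ is a torus.  \medskip

The proof uses very little about $\C^{2}$ other than its torus action,
and it will be given in the following generality.

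\begin{defn} \label{defn:toric}
    A \emph{weighted toric manifold} is a K\"ahler manifold $(M,
    \omega, J)$ of complex dimension $n \geq 2$, together with a
    smooth function $f$, having these properties:
    \begin{enumerate}
	\item $(M,\omega)$ is the symplectic toric manifold of a
	Delzant polyhedron $B \subset \R^{n}$ with at least one
	vertex, acted on by the torus $T = \R^{n} / 2 \pi \Lambda$;
	\item in action-angle coordinates $(\mu,\theta) \in
	\mathrm{int}(B) \times T$ the K\"ahler structure has the
	standard form \cite{guillemin,abreu}
	$$\omega = \sum \dif \mu_{j} \wedge \dif \theta_{j} \, , \qquad
	\dif s^{2} = \sum G_{jl} \, \dif \mu_{j} \dif \mu_{l} + \sum
	G^{jl} \, \dif \theta_{j} \dif \theta_{l} \, ,$$
	where $G_{jl}$ is the Hessian of a symplectic potential
	$G(\mu)$;
	\item $f$ is $T$-invariant and the Ricci form satisfies
	$\mathrm{Ric} + \mi \partial \bar{\partial} f = \omega$.
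    \end{enumerate}
    A Lagrangian immersion into $M$ is called a \emph{soliton} if $H +
    \frac{1}{2} (\nabla f)^{\perp} = 0$.
\end{defn}

For $M = \C^{n}$ and $f = \frac{1}{2} |z|^{2}$, the solitons are the
solutions of \eqref{eqn:shrinker}.  For a toric K\"ahler-Einstein Fano
manifold and $f=0$, they are the minimal Lagrangian submanifolds.  The
toric K\"ahler-Ricci solitons of Wang and Zhu \cite{wz} provide other
examples.  The Main Theorem is thus a case of the next result.

\begin{thm} \label{thm:toric}
    Let $M$ be a weighted toric manifold of dimension $n$.
    \begin{enumerate}
	\item If $n=2$, the Main Theorem holds for solitons in $M$,
	with constants depending on $M$.
	\item If $n \geq 3$, then for every $g \geq 2$ the manifold
	$S_{g} \times T^{n-2}$ admits simple soliton immersions into
	$M$ of arbitrarily large volume.
    \end{enumerate}
\end{thm}

Minimal Lagrangian tori in toric K\"ahler-Einstein manifolds were
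constructed by Goldstein \cite{goldstein}.  In $\C P^{2}$, surfaces of
higher genus are due to Haskins and Kapouleas \cite{hk}, who used
gluing, and to Heller, Ouyang and Pedit \cite{hop}, who used loop
groups.  Both constructions rely on the homogeneous metric.  Theorem
\ref{thm:toric} also applies to metrics which are not known explicitly,
such as the K\"ahler-Einstein metric on $\C P^{2}$ blown up at three
points.

The method has a parallel in Butscher's work \cite{butscher} on minimal
Lagrangian submanifolds with boundary.  He confines the boundary to a
submanifold of codimension two, which he calls a scaffold.  This turns
the deformation problem into an elliptic boundary value problem, and
the Implicit Function Theorem can then be applied.  His scaffolds are
symplectic and lead to Neumann conditions.  The ones needed here also
have codimension two, but they are coisotropic and lead to Dirichlet
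conditions.  Let $\sigma$ be the anti-holomorphic isometry of $M$ given
by $\sigma(\mu,\theta) = (\mu,-\theta)$.

\begin{defn} \label{defn:scaffold}
    Let $\Gamma \subset T$ be a closed subgroup of codimension two.
    The \emph{scaffold} of $\Gamma$ is the union $W$ of the fixed
    point sets of the involutions $\gamma \sigma$, for $\gamma \in
    \Gamma$.  Over the interior of $B$ it is the set $\{ 2 \theta \in
    \Gamma \}$.
\end{defn}

In $\C^{2}$, a scaffold is a finite union of Lagrangian planes.  If
$\Gamma$ is $\eps$-dense in $T$, then $W$ cuts the submanifolds
considered below into pieces of width about $\eps$.  The linearized
soliton operator has many small eigenvalues on the whole submanifold,
but its Dirichlet problem on such thin pieces is uniformly invertible.
A rough approximate solution can therefore be corrected, and the
symmetry makes the corrected pieces fit together smoothly.

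\medskip \noindent \textsc{Further remarks:} Several ideas are
borrowed.  Assembling a closed surface by reflection goes back to
Lawson \cite{lawson}, and special Lagrangians with Lagrangian boundary
conditions were studied by Solomon and Yuval \cite{sy}.  The
approximate solution is a Lagrangian lift of a tropical curve with one
vertex, in the sense of Matessi \cite{matessi} and Mikhalkin
\cite{mikhalkin}.  The model at the vertex is the one that Chiu, Li and
Lin \cite{cll} use to glue special Lagrangians in $T^{\ast} T^{n}$.  In
$\C^{2}$ the edges are pieces of Lee-Wang surfaces.  Finally, a large
finite subgroup of the torus, with a doubly periodic limit along the
Clifford torus, also governs the surfaces of \cite{hop}.  \medskip

The same boundary value problem applies to \emph{Hamiltonian
stationary} Lagrangians, which are the critical points of volume under
Hamiltonian deformations \cite{oh}.  The tori of this kind in $\C^{2}$
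were described by H\'elein and Romon \cite{hr}.

\begin{maincor}[Hamiltonian Stationary Theorem]
    Theorem \ref{thm:toric} remains true when solitons are replaced by
    Hamiltonian stationary Lagrangian immersions.  In particular, all
    but finitely many closed connected surfaces of even Euler
    characteristic have simple Hamiltonian stationary Lagrangian
    immersions into $\C^{2}$.
\end{maincor}

Section \ref{sect:formulating} chooses the scaffold, builds the
approximate solution and describes the deformations which respect the
scaffold.  Section \ref{sect:proof} solves the resulting equation and
so proves Theorem \ref{thm:toric} and the Main Theorem.  The Corollary
is deduced in Section \ref{sect:cor}.

\section{Formulating the Boundary Value Problem}

\label{sect:formulating}

\subsection{Introduction}

Fix a weighted toric manifold $M$.  A Lagrangian immersion $X$ is a
soliton exactly when the 1-form
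$$\alpha_{X} = \big\langle H + \tfrac{1}{2} \nabla f , \, J \, \dif
X(\cdot) \big\rangle$$
vanishes.  This form does not change when the metric is multiplied by a
constant.  Let $\Omega$ be a locally defined, nowhere vanishing
holomorphic $n$-form, and let $\vartheta_{\Omega}(X)$ be the argument
of $X^{\ast} \Omega$, which is defined modulo $\pi$.  The mean
curvature of $X$ is given by the standard formula $H = J \nabla
\vartheta_{\Omega}(X) + (\nabla \log |\Omega|)^{\perp}$; see
\cite{behrndt}.  Consequently,
\begin{equation}
    \alpha_{X} = \dif \vartheta_{\Omega}(X) + X^{\ast} A_{\Omega} \, ,
    \qquad \mbox{where} \quad A_{\Omega} = \dif \big( \log |\Omega| +
    \tfrac{1}{2} f \big) \circ J \, .
    \label{eqn:alpha}
\end{equation}
Since $\mathrm{Ric} = 2 \mi \partial \bar{\partial} \log |\Omega|$,
condition (3) of Definition \ref{defn:toric} and the Cauchy-Riemann
equations give
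\begin{equation}
    \dif A_{\Omega} = - \omega \qquad \mbox{and} \qquad A_{\me^{q}
    \Omega} = A_{\Omega} - \dif \, \Im (q)
    \label{eqn:gauge}
\end{equation}
for every holomorphic function $q$.

Over the interior of $B$, the functions $\zeta_{j} = \partial G /
\partial \mu_{j} + \mi \theta_{j}$ are local holomorphic coordinates.
The $T$-invariant form $\Omega_{0} = \dif \zeta_{1} \wedge \cdots
\wedge \dif \zeta_{n}$ has a simple pole along each toric divisor.  The
form $A_{\Omega_{0}}$ is a combination of the $\dif \theta_{j}$ with
coefficients depending on $\mu$.  By \eqref{eqn:gauge}, $B$ can be
translated so that $A_{\Omega_{0}} = - \mu \cdot \dif \theta$.  Writing
$\vartheta = \vartheta_{\Omega_{0}}(X)$, one then has
\begin{equation}
    \alpha_{X} = \dif \vartheta - \mu \cdot \dif \theta
    \label{eqn:alphatoric}
\end{equation}
over the interior of $B$.

With this normalization, the facet of $B$ with primitive inward normal
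$\nu \in \Lambda$ lies in the hyperplane $\nu \cdot \mu = -1$.  To see
this, take $k$ in the dual lattice $\Lambda^{\ast}$ with $k \cdot \nu =
1$.  The form $\Omega = \me^{k \cdot \zeta} \Omega_{0}$ is holomorphic
and non-zero over the interior of the facet, so $A_{\Omega} = -(\mu +
k) \cdot \dif \theta$ is smooth there.  It must therefore vanish there
on the vector field generated by $\nu$, which is zero over the facet.
In particular, $0$ is an interior point of $B$.  In $\C^{n}$ one has
$\mu_{j} = \frac{1}{2} |z_{j}|^{2} - 1$, and the torus $\mu = 0$ is the
shrinking Clifford torus.  From now on, linear coordinates are chosen
so that $G_{jl}(0) = \delta_{jl}$.

\subsection{Choosing the Scaffold}

Call a vector $k \neq 0$ \emph{regular} if the ray $\R_{+} k$ leaves
$B$ through the relative interior of a facet, and let $\nu(k)$ be the
primitive inward normal of that facet.  Regularity is an open
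condition, and $\nu(k)$ is locally constant.  A \emph{triple} consists
of regular vectors $k_{1}, k_{2}, k_{3}$ with $k_{1} + k_{2} + k_{3} =
0$ and with $k_{1}, k_{2}$ linearly independent.  Indices are read
modulo 3.  For a triple in $\Lambda^{\ast}$, put
$$\Gamma = \{ \theta \in T : k_{1} \cdot \theta \equiv k_{2} \cdot
\theta \equiv 0 \bmod 2 \pi \} \, , \qquad \nu_{i} = \nu(k_{i}) \, ,
\qquad a_{i} = k_{i} \cdot \nu_{i} \in \Z \, .$$
The \emph{index} $N$ of the triple is the number of components of
$\Gamma$.  It equals the greatest common divisor of the $2 \times 2$
minors of $(k_{1}, k_{2})$ in a basis of $\Lambda^{\ast}$.  The triple
is of \emph{type I} if $a_{1}$ is odd and $a_{1} + a_{2} + a_{3}$ is
even.  It is of \emph{type II} if all the $a_{i}$ are even.

\begin{lemma} \label{lemma:triples}
    There is a compact set $\mathcal{K}$ of triples with the following
    properties.
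    \begin{enumerate}
	\item Suppose $n=2$.  For every large $N$ there is a lattice
	triple of type I and index $N$ with $(\eps k_{1}, \eps k_{2},
	\eps k_{3}) \in \mathcal{K}$, where $\eps = N^{-1/2}$.  If $N$
	is even, there is also one of type II.
	\item Suppose $n \geq 3$.  For every $N \geq 1$ there are
	arbitrarily small $\eps > 0$ and lattice triples of type I and
	index $N$ with $(\eps k_{1}, \eps k_{2}, \eps k_{3}) \in
	\mathcal{K}$.
    \end{enumerate}
\end{lemma}

\begin{proof}

The rays from $0$ which stay in $B$ form a closed convex cone.  This
cone contains no line, because $B$ has a vertex.  Since the unit sphere
is connected, the cone and its negative do not cover $\R^{n}$.  The
rays which meet a face of codimension two are nowhere dense.  Hence
there is a vector $e$ such that $e$ and $-e$ are both regular.  Put
$\nu_{\pm} = \nu(\pm e)$, and choose closed conical neighbourhoods
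$\mathcal{C}_{\pm}$ of $\pm e$ whose non-zero vectors are regular with
normal $\nu_{\pm}$.  The triples will have $k_{1}, k_{3} \in
\mathcal{C}_{-}$ and $k_{2} \in \mathcal{C}_{+}$, so that
\begin{equation}
    a_{1} + a_{2} + a_{3} = (\nu_{+} - \nu_{-}) \cdot k_{2} \, .
    \label{eqn:parity}
\end{equation}
Fix a non-zero class $y_{0} \in \Lambda^{\ast} / 2 \Lambda^{\ast}$ on
which $\nu_{+} - \nu_{-}$ is even.

Suppose $n=2$, and identify $\Lambda^{\ast}$ with $\Z^{2}$.  Classes
$x \neq 0$ and $y$ modulo 2 will be prescribed for $k_{1}$ and $k_{2}$.
Take $y=0$ if $N$ is even and $y = y_{0}$ if $N$ is odd.  For type I,
let $x$ be one of the two classes on which $\nu_{-}$ is odd, chosen
different from $y$.  For type II, let $x$ be the non-zero class on
which $\nu_{-}$ is even.  In each case $\det(x,y) \equiv N \bmod 2$,
and \eqref{eqn:parity} shows that these classes produce the required
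type.

Choose a closed sector $\mathcal{C}' \subset \mathcal{C}_{-}$ with
non-empty interior which meets the line $\R e$ only at $0$, and orient
$\Z^{2}$ so that $\det(\cdot, e) > 0$ on $\mathcal{C}' \setminus \{0\}$.
Fix a small $\eta > 0$.  The primitive vectors in the class $x$ have
positive density in every sector, so for large $N$ one of them
satisfies $k_{1} \in \mathcal{C}'$ and $\eta \sqrt{N} \leq |k_{1}| \leq
2 \eta \sqrt{N}$.  The solutions of $\det(k_{1}, k_{2}) = N$ in the
class $y$ form an arithmetic progression with step $2 k_{1}$.  The line
containing them crosses $\R_{+} e$ at a distance from the origin
comparable to $\sqrt{N} / \eta$.  Take $k_{2}$ within $|k_{1}|$ of the
crossing point.  Then $k_{2}$ and $k_{3} = -k_{1} - k_{2}$ make angles
$O(\eta^{2})$ with $e$ and $-e$.  They lie in $\mathcal{C}_{+}$ and
$\mathcal{C}_{-}$ once $\eta$ is small.  The vectors $\eps k_{i}$ are
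bounded and $\det(\eps k_{1}, \eps k_{2}) = 1$, which proves (1).

Now suppose $n \geq 3$.  Choose independent lattice vectors $p$ and $q$
such that $p$ is primitive and lies in the class $y_{0}$, the vectors
$p$ and $-p-q$ are interior to $\mathcal{C}_{-}$, and $q$ is interior
to $\mathcal{C}_{+}$.  This is achieved by taking $q$ long and nearly
parallel to $e$.  There is a basis $e_{1}, \ldots, e_{n}$ of
$\Lambda^{\ast}$ with $p = e_{1}$ and $q = q_{1} e_{1} + q_{2} e_{2}$,
where $q_{2} > 0$.  Since $\nu_{-}$ is primitive, one can arrange that
$\nu_{-} \cdot e_{3}$ is odd by adding another basis vector to $e_{3}$
if necessary.  For a large integer $j$, put $\ell = 2 N q_{2} j$ and
$$k_{1} = \ell p + e_{3} \, , \qquad k_{2} = \ell q + N p \, , \qquad
\eps = 1/\ell \, .$$
The index is $\gcd(\ell q_{1} + N, \ell q_{2}) = N \gcd(2 q_{1} q_{2} j
+ 1, 2 q_{2}^{2} j) = N$.  The triple is of type I by
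\eqref{eqn:parity}, and $(\eps k_{1}, \eps k_{2})$ tends to $(p,q)$ as
$j \rightarrow \infty$.  This proves (2).
\end{proof}

For the rest of the paper, $(k_{1}, k_{2}, k_{3})$ is one of these
triples, $\eps$ is small, and $W$ is the scaffold of $\Gamma$.
Constants denoted by $c$ and $C$ are positive and depend only on $M$,
on $\mathcal{K}$ and on the number of derivatives involved.  The
\emph{rescaled metric} is $\eps^{-2} \dif s^{2}$.  All distances and
norms refer to it, or to the metric it induces on a submanifold, unless
the contrary is stated.  The lengths $|\mu|$ and $|k_{i}|$ remain
Euclidean.

Let $\G$ be the group generated by $\Gamma$ and $\sigma$, and define
$\mathrm{sgn} : \G \rightarrow \{ \pm 1 \}$ by $h^{\ast} \omega =
\mathrm{sgn}(h) \, \omega$.  A function or form $u$ on a manifold with
a $\G$-action is called \emph{odd} if $h^{\ast} u = \mathrm{sgn}(h) \,
u$ for all $h \in \G$.

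\subsection{Constructing the Approximate Solution}

The approximate solution consists of two copies of a pair of pants,
both concentrated near the torus $\mu = 0$, joined by three tubes which
cross the toric divisors.  It is built in three steps.

\smallskip \noindent \textsc{Step 1: The tubes.}  Define
$$C_{i} = \{ \theta \in T : k_{i} \cdot \theta \equiv \pi \bmod 2 \pi
\} \qquad \mbox{and} \qquad Y_{i} = \R_{+} k_{i} \times C_{i} \, .$$
The half-cylinder $Y_{i}$ is Lagrangian, and $\mu \cdot \dif \theta$
vanishes on it.  Its tangent spaces are spanned by $(k_{i}, 0)$ and by
$(0,\xi_{1}), \ldots, (0,\xi_{n-1})$, where the $\xi_{j}$ form a basis
of $k_{i}^{\perp}$.  The value of $\Omega_{0}$ on this frame is
$\mi^{n-1} \det \big( (G_{jl}) k_{i}, \xi_{1}, \ldots, \xi_{n-1}
\big)$.  Hence $\vartheta \equiv (n-1) \pi / 2$ modulo $\pi$.  By
\eqref{eqn:alphatoric}, the part of $Y_{i}$ over the interior of $B$ is
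an exact soliton, and so are its translates under $T$.

Let $\mu^{(i)}$ be the point where $\R_{+} k_{i}$ leaves $B$.  For
$\theta \in C_{i}$ and $0 < |r| < 1$, put
\begin{equation}
    \tau_{i}(r,\theta) =
    \begin{cases}
	\big( (1-r^{2}) \mu^{(i)}, \, \theta \big) & \mbox{if } r > 0
	\, , \\
	\big( (1-r^{2}) \mu^{(i)}, \, \theta + \pi \nu_{i} \big) &
	\mbox{if } r < 0 \, .
    \end{cases}
    \label{eqn:tube}
\end{equation}
Complete $\nu_{i}$ to a basis of $\Lambda$.  Let $\theta'$ be the angle
coordinate belonging to $\nu_{i}$, and let $(\mu'', \theta'')$ be the
action-angle coordinates belonging to the other basis vectors.  Smooth
coordinates on $M$ near the interior of the facet are $\mu''$,
$\theta''$ and $w = \sqrt{2(1 + \nu_{i} \cdot \mu)} \, \me^{\mi
\theta'}$.  Along $\tau_{i}$ one has $w = \sqrt{2} \, r \me^{\mi
\theta'}$ for both signs of $r$, where $\theta'$ now refers to the
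point $\theta \in C_{i}$.  Thus $\tau_{i}$ extends smoothly across
$r=0$.  It is an immersion there because $k_{i} \cdot \nu_{i} \neq 0$,
so that $\theta''$ is a local coordinate system on $C_{i}$.  By
continuity, $\tau_{i}$ is a soliton on all of $(-1,1) \times C_{i}$.

\smallskip \noindent \textsc{Step 2: The pair of pants.}  Let $E$ be
the plane spanned by the $k_{i}$.  Make an orthogonal change of
coordinates so that $E = \R^{2} \times \{0\}$ and $[k_{1}, k_{2}] > 0$,
where $[\cdot,\cdot]$ is the determinant on $E$.  Then $[k_{i},
k_{i+1}] > 0$ for every $i$.  On $E \times T$, define
$$\chi_{i} = \exp \big( [\mu, k_{i}] + \mi \, k_{i} \cdot \theta \big)
\, .$$
These functions satisfy $\chi_{1} \chi_{2} \chi_{3} = 1$, and $(\chi_{1},
\chi_{2})$ identifies $(E \times T)/\Gamma$ with $(\C^{\ast})^{2}$.
The three equations $1 + \chi_{i} + \chi_{i+1}^{-1} = 0$ are equivalent
to one another.  Let $P \subset E \times T$ be the $n$-dimensional
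submanifold that they define.  It is $\G$-invariant, because $\sigma$
conjugates each $\chi_{i}$.  The quotient $P / \Gamma$ is a sphere with
three punctures.  The loops around the punctures generate $\pi_{1}
\big( (\C^{\ast})^{2} \big)$, so $P$ is connected.

Each $\chi_{i}$ is a holomorphic function of $\mu_{1} + \mi \theta_{2}$
and $\mu_{2} - \mi \theta_{1}$.  Locally, $P$ is therefore the product
of a holomorphic curve in these two variables with the coordinate plane
of $\theta_{3}, \ldots, \theta_{n}$.  Now
\begin{align*}
    \dif (\mu_{1} + \mi \theta_{2}) \wedge \dif (\mu_{2} - \mi
    \theta_{1}) &= \Re \big( \dif (\mu_{1} + \mi \theta_{1}) \wedge
    \dif (\mu_{2} + \mi \theta_{2}) \big) \\
    &\quad - \mi \, ( \dif \mu_{1} \wedge \dif \theta_{1} + \dif
    \mu_{2} \wedge \dif \theta_{2} ) \, .
\end{align*}
It follows that $P$ is Lagrangian, and that the \emph{flat} form
$\bigwedge_{j} \dif (\mu_{j} + \mi \theta_{j})$ has argument $(n-1) \pi
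/ 2$ modulo $\pi$ on $P$.

In the coordinates $(m,\varphi) = (\mu,\theta)/\eps$, the local
equations of $P$ depend only on the triple $(\eps k_{i}) \in
\mathcal{K}$.  All estimates for $P$ in these coordinates are therefore
uniform.  At the $i$-th puncture, $\chi_{i} \rightarrow -1$ and
$|\chi_{i+1}| \rightarrow \infty$.  Rotate $E$ so that $k_{i}$ points
along the first axis.  The equation $\log(-\chi_{i}) = \log(1 +
\chi_{i+1}^{-1})$ and the Implicit Function Theorem show that, for
$m_{1} \geq C$, this end of $P$ is a graph over $Y_{i}$.  The graph is
described by $m_{2}$ and by the displacement $\delta \varphi_{1}$ of
$\varphi_{1}$, which are $O(\me^{-c m_{1}})$ together with all their
derivatives.  Put $U = -\int_{m_{1}}^{\infty} \delta \varphi_{1} \,
\dif m_{1}$.  This is an odd function on $Y_{i}$ with the same decay,
and the Lagrangian condition gives
\begin{equation}
    \delta \varphi_{1} = \frac{\partial U}{\partial m_{1}} \, , \qquad
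    m_{2} = - \frac{\partial U}{\partial \varphi_{2}} \, .
    \label{eqn:end}
\end{equation}

In \eqref{eqn:end}, multiply $U$ by a standard cut-off function of
$m_{1}$ which equals $1$ for $m_{1} \leq \eps^{-1/2}$ and $0$ for
$m_{1} \geq \eps^{-1/2} + 1$.  Doing so on all three ends gives a
$\G$-invariant Lagrangian submanifold, which coincides with $Y_{1} \cup
Y_{2} \cup Y_{3}$ where $|\mu| \geq C \eps^{1/2}$.  Let $P'$ be its
part over the interior of $B$, regarded as a submanifold of $M$.

\smallskip \noindent \textsc{Step 3: Closing up.}  Choose $t \in T$
with
\begin{equation}
    k_{i} \cdot t \equiv \pi a_{i} \bmod 2 \pi \qquad \mbox{for } i =
    1, 2, 3 \, .
    \label{eqn:shift}
\end{equation}
The first two conditions can be met because $k_{1}$ and $k_{2}$ are
independent, and the third follows because $a_{1} + a_{2} + a_{3}$ is
even.  For type II, take $t=0$.  By \eqref{eqn:shift}, $C_{i} + t =
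C_{i} + \pi \nu_{i}$.  So, for small $|r|$, the tube $\tau_{i}$
parametrizes the $i$-th end of $P'$ when $r>0$ and the $i$-th end of
$P' + t$ when $r<0$.  The disjoint union
$$\Sigma = P' \sqcup C_{1} \sqcup C_{2} \sqcup C_{3} \sqcup (P' + t)$$
is thus a closed connected manifold, with the tubes serving as collars
around the $C_{i}$, and it comes with a Lagrangian immersion $X :
\Sigma \rightarrow M$.  The sets $P'$ and $P'+t$ will be called the
\emph{layers} of $\Sigma$.

Since $2t \in \Gamma$, both layers are $\G$-invariant.  Letting $\G$
act on the tubes by $(r,\theta) \mapsto (r, \gamma \pm \theta)$ gives
an action on $\Sigma$ for which $X$ is equivariant.  For type II there
is also an involution $\iota$ of $\Sigma$ with $X \circ \iota = X$.  It
exchanges the layers and acts on the tubes by $(r,\theta) \mapsto (-r,
\theta + \pi \nu_{i})$.  It has no fixed points and commutes with $\G$.
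In this case $\iota$ is adjoined to $\G$, acting trivially on $M$ and
having sign $+1$.

\medskip \noindent \textsc{Note:} Along $C_{i}$, the vector $\partial /
\partial r$ is symplectically orthogonal to the toric divisor.  Each
layer therefore meets the divisors in the way that \cite{butscher}
requires of a Lagrangian and a symplectic scaffold.  \medskip

Let $Z \subset \Sigma$ be the set of points fixed by one of the
involutions $\gamma \sigma$, with $\gamma \in \Gamma$.  It is the
hypersurface on which $k_{1} \cdot \theta$ and $k_{2} \cdot \theta$ lie
in $\pi \Z$.  It is mapped into the scaffold $W$, and every odd
function vanishes on it.

\begin{prop} \label{prop:approx}
    For small $\eps$, the immersion $X$ has the following properties.
    \begin{enumerate}
	\item Its image lies in a fixed compact subset of $M$, and its
	second fundamental form is bounded by $C$ in each $C^{l}$ norm.
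	\item Every point of $\Sigma$ is within intrinsic distance $C$
	of $Z$.
	\item $\alpha_{X} = \dif \Phi$ for a smooth odd function $\Phi$
	with $\Vert \Phi \Vert_{C^{l}} \leq C \eps^{1/2}$.
	\item $\Sigma$ is diffeomorphic to $S_{N+1} \times T^{n-2}$.
	For type II, the involution $\iota$ reverses orientation.
	\item The volume of $X$ in the original metric lies between
	$c/\eps$ and $C/\eps$.
    \end{enumerate}
\end{prop}

\begin{proof}

(1) The directions of the $k_{i}$ range over a compact set of regular
directions.  By the formulae in Step 1, the tubes therefore stay in a
compact set and have bounded geometry even in the original metric.
Where $|\mu| \leq C \eps^{1/2}$, the rescaled metric differs from $\dif
m^{2} + \dif \varphi^{2}$ by $O(\eps^{1/2})$ in each $C^{l}$, and the
bounds follow from Step 2.

(2) The image of $Z$ in $P/\Gamma$ is the real locus of the curve $1 +
\chi_{1} + \chi_{2}^{-1} = 0$.  It runs out along each of the three
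cylindrical ends, so it lies within bounded distance of every point.
Paths in $P/\Gamma$ lift to paths in $P$ of comparable rescaled length.
On $C_{i}$, moving in the direction in $E$ perpendicular to $k_{i}$
changes $k_{i+1} \cdot \theta$ at a rate of at least $c/\eps$ per unit
of Euclidean length, so a value in $\pi \Z$ is reached within rescaled
distance $C$.  This deals with the tubes, and also with the cut-off
regions, which are small equivariant graphs over the $Y_{i}$.  Finally,
translation by $t$ preserves the condition defining $Z$.

(3) The closed form $\mu \cdot \dif \theta$ on $P'$ is
$\Gamma$-invariant and annihilates the orbits of $\Gamma$, since $\mu
\in E$.  It descends to the three-holed sphere $P'/\Gamma$ and vanishes
near all three ends, so it has no periods.  Write it as $\dif b$ with
$b$ invariant under $\Gamma$.  As $\sigma^{\ast} \dif b = - \dif b$,
the additive constant can be chosen to make $b$ odd.  Then $b = 0$ on
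$Z$.  On the cylindrical part of each end of $P'/\Gamma$ the function
$b$ is constant, and hence zero.  Elsewhere $\dif b = \eps \mu \cdot
\dif \varphi$ with $|\mu| \leq C \eps^{1/2}$, so (2) gives $\Vert b
\Vert_{C^{l}} \leq C \eps^{3/2}$.

Next, on the region $|\mu| \leq C \eps^{1/2}$, the form $\Omega_{0} =
\bigwedge_{j} \big( \sum_{l} G_{jl} \, \dif \mu_{l} + \mi \, \dif
\theta_{j} \big)$ agrees with the flat form up to a relative error
$O(\eps^{1/2})$ in each $C^{l}$.  The cut-off changes the argument of
the flat form by an exponentially small amount.  Hence $\vartheta -
(n-1) \pi/2$ has a determination $\vartheta'$ on $P'$ with $\Vert
\vartheta' \Vert_{C^{l}} \leq C \eps^{1/2}$.  It vanishes on the
cylindrical parts by Step 1, and it is odd because $\sigma^{\ast}
\Omega_{0} = \overline{\Omega}_{0}$.  Define $\Phi = \vartheta' - b$ on
$P'$, transfer it to the second layer by translation, and extend it by
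zero over the $C_{i}$.  The result is odd because $2t \in \Gamma$, and
$\dif \Phi = \alpha_{X}$ by \eqref{eqn:alphatoric}.

(4) By the estimate for $\vartheta'$, the $n$-form $X^{\ast} \Re (
\mi^{1-n} \Omega_{0} )$ vanishes nowhere on the layers.  Since
$\Omega_{0}$ is $T$-invariant, \eqref{eqn:tube} shows that on each tube
this form is invariant under $(r,\theta) \mapsto (-r,\theta)$.  The
orientation it defines therefore flips across $r=0$.  Using this
orientation on the first layer and the opposite one on the second gives
an orientation of $\Sigma$, which $\iota$ reverses.

The identity component $T_{0} \cong T^{n-2}$ of $\Gamma$ acts freely on
$\Sigma$.  Each layer of the closed orientable surface $\Sigma / T_{0}$
is an $N$-fold cover of a three-holed sphere.  So $\Sigma/T_{0}$ has
Euler characteristic $-2N$ and genus $N+1$.  A splitting $T = T_{0}
\times T'$ trivializes the principal bundle $\Sigma \rightarrow \Sigma
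/ T_{0}$ over the layers and the tubes, and the transition functions
are locally constant.  A flat principal torus bundle over a closed
orientable surface has vanishing Chern classes and is trivial.

(5) In the Euclidean metric of $T$, the volume of $C_{i}$ is a fixed
multiple of $|k_{i}|$, which is comparable to $1/\eps$.  The tubes have
volume comparable to this.  The remaining part of $P'/\Gamma$ has area
$O(\eps^{2} \cdot \eps^{-1/2})$ in the original metric, and the orbits
of $\Gamma$ have volume $O(\eps^{-2})$.  This part thus contributes
only $O(\eps^{-1/2})$.
\end{proof}

By Proposition \ref{prop:approx}(1), each point of $\Sigma$ has a
neighbourhood of uniform size on which $X$ is a graph over its tangent
plane, with uniform bounds on all derivatives.  H\"older norms and
elliptic estimates will be taken in these charts.

\subsection{Deformations Which Respect the Scaffold}

The nearby Lagrangian immersions have to be parametrized so that $Z$
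stays on $W$.  In \cite{butscher} the metric is modified to make the
scaffold totally geodesic.  Here it is enough to make the Lagrangian
neighbourhood equivariant, since $W$ is a union of fixed point sets of
isometries.  Let $\lambda$ be the tautological 1-form of $T^{\ast}
\Sigma$, and let $h \in \G$ act on $T^{\ast} \Sigma$ by $\mathrm{sgn}(h)
\, (h^{-1})^{\ast}$.

\begin{lemma} \label{lemma:weinstein}
    There is a $\G$-equivariant map $\Theta$ from the disc bundle $\{
    |\xi| < c \} \subset T^{\ast} \Sigma$ to $M$ with the following
    properties:
    \begin{enumerate}
	\item along the zero section, $\Theta = X$ and the derivative
	of $\Theta$ in the fibre direction is $\xi \mapsto J \, \dif
	X(\xi^{\sharp})$;
	\item $\Theta^{\ast} (\eps^{-2} \omega) = - \dif \lambda$; and
	\item the derivatives of $\Theta$ of each order are bounded
	independently of $\eps$.
    \end{enumerate}
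\end{lemma}

\begin{proof}

The map $\Theta_{0}(\xi) = \exp \big( J \, \dif X(\xi^{\sharp}) \big)$
is equivariant and satisfies (1) and (3).  The forms $\Theta_{0}^{\ast}
(\eps^{-2} \omega)$ and $- \dif \lambda$ agree at every point of the
zero section, and both are odd.  Integrating their difference along the
rays of the fibres gives an odd primitive, which vanishes to second
order on the zero section.  Apply Moser's argument \cite[Chapter
3]{mcduff} with this primitive.  The vector field that arises is
$\G$-invariant and vanishes to second order on the zero section.  Its
bounds depend only on those in Proposition \ref{prop:approx}(1) and on
the local geometry of the rescaled metric.  Its flow therefore exists
up to time one on a disc bundle of uniform radius, and composing
$\Theta_{0}$ with the time-one map gives $\Theta$.
\end{proof}

If $u$ is an odd function with small $C^{2}$ norm, then $\dif u$ is a
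$\G$-invariant section of $T^{\ast} \Sigma$.  Hence
$$X_{u} = \Theta \circ \dif u$$
is an equivariant Lagrangian immersion, and in particular $X_{u}(Z)
\subset W$.  On each component of $\Sigma \setminus Z$, the function
$u$ satisfies the Dirichlet boundary condition.

\section{Proof of the Main Theorem}

\label{sect:proof}

\subsection{Defining the Differential Operator}

Fix $\beta \in (0,1)$, and let $\X^{l}$ be the Banach space of odd
functions of class $C^{l,\beta}$ on $\Sigma$, with norm $\Vert \cdot
\Vert_{l,\beta}$.  The equation $\alpha_{X_{u}} = 0$ is of third order
in $u$, but it can be integrated once.

\begin{prop} \label{prop:operator}
    There is a second order differential operator $\Psi$, which maps a
    ball of radius $c$ in $\X^{l+2}$ to $\X^{l}$, such that
    $\alpha_{X_{u}} = \dif \Psi(u)$ for smooth $u$.  It has the form
    \begin{equation}
	\Psi(u) = \Phi + L u + Q(u) \, , \qquad L u = \Delta u +
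	\langle V, \nabla u \rangle + \eps^{2} u \, ,
	\label{eqn:operator}
    \end{equation}
    where $V$ is a vector field bounded by $C$ in each $C^{l}$ norm,
    $Q(0) = 0$, and
    \begin{equation}
	\Vert Q(u) - Q(v) \Vert_{l,\beta} \leq C \big( \Vert u
	\Vert_{l+2,\beta} + \Vert v \Vert_{l+2,\beta} \big) \Vert u - v
	\Vert_{l+2,\beta} \, .
	\label{eqn:quadratic}
    \end{equation}
\end{prop}

\begin{proof}

Work over a small ball in $\Sigma$, and choose a nowhere vanishing
holomorphic $n$-form $\Omega$ near its image.  Let $\varpi : T^{\ast}
\Sigma \rightarrow \Sigma$ be the projection.  By \eqref{eqn:gauge} and
Lemma \ref{lemma:weinstein}, the 1-form
$$\Theta^{\ast} A_{\Omega} - \varpi^{\ast} X^{\ast} A_{\Omega} -
\eps^{2} \lambda$$
is closed and pulls back to zero on the zero section.  It thus equals
$\dif \kappa_{\Omega}$ for a unique function $\kappa_{\Omega}$
vanishing on the zero section.  Define
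\begin{equation}
    \Psi(u) = \Phi + \big( \vartheta_{\Omega}(X_{u}) -
    \vartheta_{\Omega}(X) \big) + \kappa_{\Omega} \circ \dif u +
    \eps^{2} u \, ,
    \label{eqn:defop}
\end{equation}
where the difference of angles is determined by continuity along the
path $s \mapsto X_{su}$.  Then $\dif \Psi(u) = \alpha_{X_{u}}$ by
\eqref{eqn:alpha}.

If $\Omega$ is replaced by $\me^{q} \Omega$, the difference of angles
increases by $\Im(q) \circ X_{u} - \Im(q) \circ X$.  By
\eqref{eqn:gauge}, the term $\kappa_{\Omega} \circ \dif u$ decreases by
the same amount.  So $\Psi(u)$ is globally defined.  To compare its
values at $p$ and $h(p)$, use the forms $h^{\ast} \Omega$ and $\Omega$
when $\mathrm{sgn}(h) = 1$, and the forms $\overline{h^{\ast} \Omega}$
and $\Omega$ when $\mathrm{sgn}(h) = -1$.  Each term of
\eqref{eqn:defop} is then multiplied by $\mathrm{sgn}(h)$, so $\Psi(u)$
is odd.

The two middle terms of \eqref{eqn:defop} add up to a smooth function
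$F(p, \dif u, \nabla^{2} u)$ with $F(p,0,0) = 0$.  The forms $\Omega$
can be taken from a fixed finite collection covering the compact set in
Proposition \ref{prop:approx}(1).  Lemma \ref{lemma:weinstein}(3) then
bounds all derivatives of $F$ uniformly.  At a point where $\dif u =
0$, Lemma \ref{lemma:weinstein}(1) shows that the tangent plane of
$X_{u}$ is spanned by the vectors $e_{j} + \sum_{l} u_{jl} J e_{l}$,
where $e_{j}$ is an orthonormal frame for $X$.  Therefore
$$F(p,0,\nabla^{2} u) = \arg \det ( I + \mi \nabla^{2} u ) \, ,$$
whose linear part is $\Delta u$.  Taylor's formula now gives
\eqref{eqn:operator} and \eqref{eqn:quadratic}.
\end{proof}

\noindent \textsc{Note:} The immersion $X_{u}$ is a soliton when
$\Psi(u)$ is constant.  This constant corresponds to the phase angle,
which in \cite{butscher} must be left free because the Neumann problem
has a cokernel.  In the present problem $\Psi(u)$ vanishes on $Z$, so
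the scaffold fixes the constant to be zero, and there will be no
cokernel.

\subsection{Analysis of the Linearized Operator}

\begin{prop} \label{prop:inverse}
    For small $\eps$, the operators $L$ and $\Delta$ are isomorphisms
    from $\X^{l+2}$ to $\X^{l}$, and their inverses have norm at most
    $C$.
\end{prop}

\begin{proof}

For $s \in [0,1]$, put $L_{s} = \Delta + s (L - \Delta)$.  These
operators preserve oddness, since $\Delta$ and $L = \Dif \Psi(0)$ do.
Let $u \in \X^{l+2}$ and $v = L_{s} u$.  As $u$ is odd, the number $K =
\sup |u|$ is the value of $u$ at some point $p$.  The function $K - u$
is non-negative, vanishes at $p$, and satisfies
$$\big| \Delta (K-u) + s \langle V, \nabla (K-u) \rangle \big| \leq
\sup |v| + \eps^{2} K \, .$$
By Proposition \ref{prop:approx}(2), there is a point $p' \in Z$ which
is joined to $p$ by a chain of at most $C$ coordinate balls of uniform
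size.  Apply the inhomogeneous Harnack inequality \cite[Theorems 9.20
and 9.22]{gt} along this chain.  Since $u(p') = 0$, it yields
$$K = (K-u)(p') \leq C \big( (K-u)(p) + \sup |v| + \eps^{2} K \big) = C
\big( \sup |v| + \eps^{2} K \big) \, .$$
Thus $K \leq C \sup |v|$ when $\eps$ is small, and the interior
Schauder estimates give
\begin{equation}
    \Vert u \Vert_{l+2,\beta} \leq C \Vert L_{s} u \Vert_{l,\beta}
    \label{eqn:apriori}
\end{equation}
uniformly in $s$ and $\eps$.

An odd function $v$ has mean value zero, because $\sigma$ is an
isometry of $\Sigma$.  The equation $\Delta u = v$ therefore has a
unique solution of mean value zero, and this solution is odd by
uniqueness.  So $L_{0} = \Delta$ is surjective.  By
\eqref{eqn:apriori} and the method of continuity, $L_{1} = L$ is
surjective as well.
\end{proof}

\subsection{Solving the Equation}

\label{sect:solving}

The zeros of $\Psi$ are the fixed points of the map $u \mapsto - L^{-1}
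\big( \Phi + Q(u) \big)$.  By Proposition \ref{prop:approx}(3),
Proposition \ref{prop:inverse} and \eqref{eqn:quadratic}, this map is a
contraction of a ball of radius $C \eps^{1/2}$ in $\X^{2}$ when $\eps$
is small.  Its fixed point $u$ is a $C^{2,\beta}$ solution of an
elliptic equation with smooth data, so it is smooth.  Hence $X_{u}$ is
a smooth soliton immersion of $\Sigma$.  For type II it is
$\iota$-invariant and descends to $\Sigma / \iota$.

The immersion $X_{u}$ is within $C \eps^{1/2}$ of $X$ in $C^{1}$.  Its
volume in the original metric is therefore comparable to $1/\eps$.

It remains to check that the immersion is simple.  Translation by $t$
multiplies $\chi_{i}$ by $(-1)^{a_{i}}$.  For type I, the submanifold
$P + t$ is thus the preimage of one of the three curves $1 \pm \chi_{1}
\pm \chi_{2}^{-1} = 0$ in which a minus sign occurs.  Fix, independently
of $\eps$, a point of the curve $1 + \chi_{1} + \chi_{2}^{-1} = 0$ lying
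on none of these three, and let $p$ be a point of the first layer above
it.  In the coordinates $(m,\varphi)$, the map $(\chi_{1}, \chi_{2})$
is a submersion near $p$ with uniform bounds.  It follows that there is
a disc $D \subset \Sigma$ about $p$, of uniform size, on which $X$ is a
graph of small slope and for which $X(\Sigma \setminus D)$ stays at
distance at least $c$ from $X(p)$.  For small $\eps$, the map $X_{u}$
is still injective on $D$, and $X_{u}(\Sigma \setminus D)$ misses
$X_{u}(p)$.  So $X_{u}$ is simple.  For type II the same argument
applies to $\Sigma/\iota$, which has a single layer.

Now use Lemma \ref{lemma:triples} and Proposition \ref{prop:approx}(4).
When $n=2$, a triple of type I with $N = g-1$ gives $S_{g}$.  A triple
of type II with $N = 2g$ gives the surface $\Sigma/\iota$, which is
non-orientable and has Euler characteristic $-2g$.  In both cases
$1/\eps$ is comparable to $\sqrt{g}$.  When $n \geq 3$, take $N = g-1$
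and let $\eps$ tend to zero.  This proves Theorem \ref{thm:toric}, and
the case $M = \C^{2}$ is the Main Theorem.  \hfill \qedsymbol

\section{Hamiltonian Stationary Submanifolds}

\label{sect:cor}

By Oh's first variation formula \cite{oh}, a Lagrangian immersion is
Hamiltonian stationary if and only if its mean curvature form $\langle
H, J \, \dif X(\cdot) \rangle$ is coclosed.  This is an equation of
fourth order for $u$.  Its linearization at $X$ is close to the
composition of the two operators in Proposition \ref{prop:inverse}, so
no new linear theory is required.

\begin{proof}[Proof of the Corollary]

By Proposition \ref{prop:operator}, the mean curvature form of $X_{u}$
is
$$\eta_{u} = \dif \Psi(u) - \tfrac{1}{2} X_{u}^{\ast} ( \dif f \circ J
) \, .$$
Let $\mathrm{div}_{u}$ be the divergence for the rescaled metric
induced by $X_{u}$, and define
$$\Psi_{1}(u) = \mathrm{div}_{u} \, \eta_{u} \, .$$
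The form $\eta_{u}$ is odd and the metric is $\G$-invariant.  Hence
$\Psi_{1}$ maps a ball of radius $c$ in $\X^{4}$ to $\X^{0}$.  It is a
smooth function of the 4-jet of $u$ with uniform bounds, so its
nonlinear part satisfies the analogue of \eqref{eqn:quadratic}.

The form $\dif f \circ J$ is a fixed smooth form on $M$.  On a compact
set it is therefore $O(\eps)$ in each rescaled $C^{l}$ norm.  Together
with Proposition \ref{prop:approx}(3), this gives $\Vert \eta_{0}
\Vert_{C^{l}} \leq C \eps^{1/2}$, and so $\Vert \Psi_{1}(0)
\Vert_{0,\beta} \leq C \eps^{1/2}$.  Moreover,
$$\Dif \Psi_{1}(0) = \Delta \circ L + R \, ,$$
where $R$ consists of two terms: the variation of $\mathrm{div}_{u}$
applied to $\eta_{0}$, and the divergence of the variation of
$-\frac{1}{2} X_{u}^{\ast} (\dif f \circ J)$.  Both have norm at most
$C \eps^{1/2}$ as operators from $\X^{4}$ to $\X^{0}$.  By Proposition
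\ref{prop:inverse}, $\Dif \Psi_{1}(0)$ has a uniformly bounded inverse
when $\eps$ is small.

The contraction argument of Section \ref{sect:solving} now produces $u
\in \X^{4}$ with $\Psi_{1}(u) = 0$ and $\Vert u \Vert_{4,\beta} \leq C
\eps^{1/2}$.  The equation is elliptic, so $u$ is smooth, and $X_{u}$
is Hamiltonian stationary.  The statements about topology, volume and
simplicity follow as before, since they used only the equivariance of
$X_{u}$ and its $C^{1}$ distance from $X$.
\end{proof}

\end{document}
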